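\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\gf}{\mathfrak g}
\newcommand{\hf}{\mathfrak h}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\gr}{\operatorname{gr}}
\title[Globalizations over quantized cones]{Smooth Fr\'echet globalizations of modules over quantized Poisson cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $A$ be a filtered algebra which quantizes a Poisson cone. The classical example is the enveloping algebra of a real reductive group $G$ at a fixed infinitesimal character, which quantizes the nilpotent cone. Much of its algebraic representation theory has been carried over to quantizations of arbitrary conical symplectic singularities (see \cite{BPW}). These include central quotients of finite $W$-algebras, spherical symplectic reflection algebras and quantized quiver varieties.

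For $G$, algebra and analysis are linked by the theorem of Casselman and Wallach (\cite{Cas}, \cite[Ch.~11]{W}). In the formulation of Bernstein and Kr\"otz \cite[Theorem 1.1]{BK}, it says that all $G$-continuous norms on a Harish-Chandra module have the same smooth vectors. In particular, intertwining operators have closed range. The proofs in these sources rest on parabolic induction and on the structure of irreducible representations. The quantitative refinements \cite{BGKKS}, \cite{GK} also concern reductive groups. For a general $A$ there is no group to integrate to and no maximal compact subgroup, and we know of no counterpart of the theorem.

We show that the theorem holds in this generality, and that its cause is the finiteness of the number of symplectic leaves.

Let us describe the setting informally. We fix a real form of the cone and an element $D\in A$ with real symbol, which takes the place of the Casimir element of a maximal compact subgroup. A {\it smooth module} is a Fr\'echet $A$-module, defined by a Hilbert norm and its Sobolev norms, on which $D$ is elliptic and on which elements with real symbol are symmetric up to lower order. Unitarity is not assumed. The module is {\it admissible} if $D$ has compact resolvent. A norm on it is {\it $A$-continuous} if the resolvent of $D$ and the quantized Hamiltonian flows are uniformly bounded for this norm. Finally, the module is {\it of nilpotent type} if the symbol of $D$ has no critical point of positive value along the symplectic leaves in its support. {\it If the cone has finitely many symplectic leaves, then every module is of nilpotent type.}

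\begin{thm}\label{main1}
Let $E$ be an admissible smooth $A$-module of nilpotent type.
\begin{enumerate}
\item All $A$-continuous norms on $E$ are Sobolev-equivalent.
\item Every continuous $A$-linear map from $E$ to a smooth module has closed range.
\item $E$ has finite length, $E$ is nuclear, and the generalized eigenvectors of $D$ span a dense subspace of $E$.
\end{enumerate}
These modules, with continuous $A$-linear maps, form an abelian category.
\end{thm}

We do not assume that the generalized eigenvectors of $D$ span a submodule. When they do, we have the analogue of a Harish-Chandra module. Call an $A$-module $V$ {\it $D$-finite} if $D$ acts locally finitely on it. A {\it globalization} of $V$ is an admissible smooth module of nilpotent type which contains $V$ as a dense submodule.

\begin{thm}\label{main2}
A $D$-finite module $V$ has at most one globalization $V^\infty$, up to unique isomorphism. The modules which have one are closed under subquotients, and on them $V\mapsto V^\infty$ is an exact and fully faithful functor.
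\end{thm}

For reductive groups this gives back the Casselman--Wallach theorem, with the Jacobson--Morozov theorem in place of all information on irreducible representations. For Cherednik algebras we also prove existence.

\begin{thm}\label{main3}
Let $A$ be the rational Cherednik algebra of a complex reflection group, with arbitrary complex parameters, and let $D$ be its Euler element. Then every module in category $\mathcal O$ has a unique globalization.
\end{thm}

We do not obtain an existence theorem for general $A$. For groups, existence remains a consequence of Casselman's subrepresentation theorem.

Sections 2 and 3 contain the definitions. In Section 4 we construct a symbol calculus and show that finitely many Hamiltonian flows push a whole energy shell of the cone inwards. Section 5 contains the main estimate. Once quantized, the flows lower the energy of a vector by a fixed factor, and they change the ratio of two norms by at most a fixed factor. A vector of energy $t$ therefore reaches a compact set after $O(\log t)$ steps, and the total loss is a power of $t$. This replaces the lower bounds for matrix coefficients in \cite{BK}. Section 6 completes the proofs of Theorems \ref{main1} and \ref{main2}, and Section 7 treats groups and Cherednik algebras.

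The language of Sobolev-equivalent norms comes from \cite{BK}. The nilpotency of wave front sets goes back to Howe \cite{Ho}, and our passage to the classical limit is close to the limit states of Nelson and Venkatesh \cite{NV}. The use of a flow along which the energy is monotone is familiar from Mourre's method \cite{Mo}. Completions of category $\mathcal O$ for Cherednik algebras over $p$-adic fields are studied in \cite{PV}.

\section{Basic theory I: quantizations}

We fix the algebraic data and isolate the one geometric property that will be used.

\subsection{Symbols}
Fix an integer $d\geq1$. A {\it quantization} is a complex algebra $A$ spanned by subspaces $A^j$, $j\in\mathbb Z$, with
$$A^j=0\ \ (j<0),\qquad 1\in A^0,\qquad A^{j-d}\subset A^j,\qquad A^iA^j\subset A^{i+j},$$
such that the center $Z$ of $\gr A:=\bigoplus_j A^j/A^{j-d}$ is finitely generated and $Z_0=\C$. For $d=1$ this is an ordinary filtration. A graded deformation over $\C[\hbar]$ with $\deg\hbar=d$ gives an example on setting $\hbar=1$. We allow $\gr A$ to be non-commutative in order to include Cherednik algebras.

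An element $a\in A^j$ is always considered together with its degree $j$. Its class $\sigma(a)\in A^j/A^{j-d}$ is its {\it symbol}. Let $A^j_Z$ be the space of $a\in A^j$ with $\sigma(a)\in Z$. Then $[A_Z^i,A^j]\subset A^{i+j-d}$, and the Jacobi identity gives $[A^i_Z,A^j_Z]\subset A_Z^{i+j-d}$. Thus $\{\sigma(a),\sigma(b)\}:=\sigma([a,b])$ is a Poisson bracket on $Z$.

We fix a graded real form $Z_\R$ of the algebra $Z$. Its elements are called {\it real}, and $X$ denotes its set of real points. We also fix $m\geq d$ and an element $D\in A^m_Z$ with real symbol $h:=\sigma(D)$.

\subsection{Modules of nilpotent type}
For an $A$-module $E$, let $X_E\subset X$ be the set of common zeros of the symbols of all $a\in A_Z^j$, $j\geq 0$, which annihilate $E$.

\begin{dfn}
$E$ is {\it of nilpotent type} if for every $x\in X_E$ with $h(x)=1$ there is $z\in Z$ with $\{z,h\}(x)\neq0$.
\end{dfn}

This property passes to subquotients. It also passes to finite direct sums, because $X_{E\oplus F}=X_E\cup X_F$.

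\begin{lem}
If the complex Poisson variety of $Z$ has finitely many symplectic leaves, then every $A$-module is of nilpotent type.
\end{lem}

\begin{proof}
The action of $\C^\times$ rescales the bracket, so it permutes the leaves. As $\C^\times$ is connected, it preserves each leaf. The Euler vector at $x$ is therefore tangent to the leaf through $x$, and so it is the value at $x$ of a Hamiltonian field $\{z,\cdot\}$. Hence $\{z,h\}(x)=mh(x)$.
\end{proof}

By a theorem of Kaledin \cite{Ka}, every symplectic singularity has finitely many leaves.

\section{Basic theory II: smooth modules}

In this section we define smooth modules, in a form which passes to subquotients. We then give a criterion which is easy to check in examples.

\subsection{Definition and first properties}
We use a large parameter $t$ and write $\hat a:=t^{-j}a$ for $a\in A^j$. A family of operators is called {\it bounded} if its operator norms are bounded uniformly in $t$. For a norm $q$ on an $A$-module we define Sobolev norms by
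$$q_l(v):=\sum_{n=0}^l q(D^nv).$$
Two norms are {\it Sobolev-equivalent} if each is dominated by a multiple of a Sobolev norm of the other.

\begin{dfn}
A {\it smooth module} is an $A$-module $E$ with a Hermitian norm $p$ which has the following properties for some $t_0\geq1$. We write $H$ for the completion of $(E,p)$ and $\dagger$ for adjoints on $H$.
\begin{enumerate}
\item[(S1)] For $t\geq t_0$ the operator $1+\hat D$ is bijective on $E$. Its inverse is denoted by $R=R_t$.
\item[(S2)] For $a\in A^j$ and all integers $k\geq j/m$, the family $\hat aR^k$ is bounded.
\item[(S3)] $\|R-R^\dagger\|\to0$ as $t\to\infty$. If $j\geq1$, $a\in A^j_Z$ has real symbol and $k\geq j/m$, then $B:=R^k\hat aR^k$ satisfies
$$\|B-B^\dagger\|=O(t^{-\min(j,d)}).$$
\item[(S4)] $E$ is complete for the norms $p_l$, $l\geq0$.
\end{enumerate}
We call $E$ {\it admissible} if $R_{t_0}$ is compact on $H$.
\end{dfn}

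We have $\hat DR=1-R$, and the resolvent identity reads
\begin{equation}\label{res}
R_{\lambda t}=SR_t,\qquad S=\lambda^m+(1-\lambda^m)R_{\lambda t},\qquad S^{-1}=\lambda^{-m}+(1-\lambda^{-m})R_t.
\end{equation}
Expanding $R^{-l}=(1+\hat D)^l$, we obtain from (S2) that
\begin{equation}\label{shift}
R^{-l}\hat aR^{l+k}\ \text{ is bounded}\qquad(a\in A^j,\ k\geq j/m,\ l\geq0).
\end{equation}
In particular $A$ acts continuously on $E$.

\begin{lem}\label{basic}
Let $E$ be a smooth module and let $H_l$ be the completion of $(E,p_l)$.
\begin{enumerate}
\item The norms $p_l(v)$, $p(R_{t_0}^{-l}v)$ and $p(v)+p(D^lv)$ are equivalent.
\item $H_l=R_{t_0}^lH$ and $E=\bigcap_lH_l$. On each $H_l$ we have $R_t\to1$ strongly as $t\to\infty$.
\item If $N\subset H_l$ is a closed subspace which is stable under $R_t$ for all large $t$, then $N\cap E$ is dense in $N$.
\end{enumerate}
\end{lem}

\begin{proof}
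(1) The first two norms are equivalent by (S2). Choose polynomials $P_1,P_2$ with $\rho^lP_1(\rho)+(1-\rho)^lP_2(\rho)=1$. Then $R^{-l}=P_1(R)+P_2(R)\hat D^l$, so the third norm dominates the second.

(2) The family $R_t$ is bounded, and $v-R_tv=t^{-m}R_tDv$ for $v\in E$. This gives the strong convergence. Together with \eqref{res} it shows that $R_{t_0}$ is injective on $H$. The rest follows from (1) and (S4).

(3) Let $u_0\in N$ and $\varepsilon>0$. Define $u_n=R_{t_n}u_{n-1}\in N\cap H_{l+n}$, where $t_n$ is so large that $p_{l+n-1}(u_n-u_{n-1})<2^{-n}\varepsilon$. The limit of the $u_n$ lies in $N\cap E$, within distance $\varepsilon$ of $u_0$.
\end{proof}

A {\it smooth submodule} of $E$ is a closed $A$-submodule which is stable under all $R_t$. Stability for large $t$ is enough, since it propagates along $[t_0,\infty)$ by Neumann series. Hence kernels and closures of images of continuous $A$-linear maps are smooth submodules. Finite length in Theorem \ref{main1} refers to smooth submodules.

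\begin{lem}\label{sub}
Let $E'\subset E$ be a smooth submodule and let $H'$ be its closure in $H$. Then $E'=E\cap H'$. With the norms of $H'$ and $H/H'$, both $E'$ and $E/E'$ are smooth modules, with the same constants in {\rm(S2)} and {\rm(S3)} as $E$. They are admissible if $E$ is.
\end{lem}

\begin{proof}
If $v\in E\cap H'$, then $Dv=\lim_{t\to\infty} t^m(1-R_t)v$ lies in $H'$. So $R_{t_0}^{-l}v\in H'$ for all $l$. Thus $v$ lies in the $p_l$-closure of $E'$ for every $l$, and hence in $E'$.

Since $R_{t_0}$ is bijective on $E'$, the Sobolev norms of $E/E'$ are equivalent to the quotients of those of $E$. This gives (S4). The operators induced on $H'$ and $H/H'$ are compressions to $H'$ and its orthogonal complement. Compression commutes with adjoints, does not increase norms and preserves compactness.
\end{proof}

\subsection{Continuous norms}
Let $B$ be as in (S3) with $j\geq d$, and let $\tau\in\R$. We call the family
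\begin{equation}\label{flow}
U=\exp(i\tau t^dB)
\end{equation}
a {\it flow}. By \eqref{shift} the operator $B$ is bounded on each $H_l$, so the exponential series converges on $E$. By (S3) the imaginary part of $t^dB$ is bounded, and therefore $\|U^{\pm1}\|\leq e^{C|\tau|}$ uniformly in $t$.

\begin{dfn}
A continuous norm $q$ on $E$ is {\it $A$-continuous} if the family $R$ and every flow are bounded with respect to $q$ for large $t$.
\end{dfn}

The norm $q$ need not be Hermitian. For the main example, let $T:E\to F$ be an injective continuous $A$-linear map into a smooth module $(F,p')$. Then $T$ commutes with $R$ and with all flows for large $t$. Hence $p'\circ T$ is $A$-continuous.

\subsection{A criterion}
Let $\Lambda\geq1$ be a self-adjoint operator with compact inverse on a Hilbert space $(H,p)$, and put $E=\bigcap_s\operatorname{dom}\Lambda^s$. An operator $T$ on $E$ has {\it order} $s$ if $\Lambda^uT\Lambda^{-u-s}$ is bounded for all $u\in\R$. Then $T^\dagger$ also has order $s$. If $T\Lambda^{-s}$ is bounded and $T$ changes the eigenvalues of $\Lambda$ by at most a bounded factor, then a dyadic decomposition shows that $T$ has order $s$.

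\begin{prop}\label{crit}
Suppose that $A$ acts on $E$ and that:
\begin{enumerate}
\item every $a\in A^j$ has order $j$;
\item $a-a^\dagger$ has order $j-d$ whenever $a\in A_Z^j$ has real symbol;
\item $D-\Lambda^m$ has order $m-d$.
\end{enumerate}
Then $E$ is an admissible smooth module.
\end{prop}

\begin{proof}
For $s\geq0$ put $\|v\|_s=p((1+\Lambda/t)^sv)$. This norm is uniformly equivalent to $p(v)+t^{-s}p(\Lambda^sv)$. So an operator $T$ of order $j\geq0$ satisfies $\|t^{-j}Tv\|_s\leq C\|v\|_{s+j}$, uniformly in $t$.

Write $1+\hat D=(1+t^{-m}\Lambda^m)+t^{-m}(D-\Lambda^m)$. By (3) and a Neumann series, this operator maps $\operatorname{dom}\Lambda^m$ bijectively onto $H$ for large $t$, and $\|Rv\|_m\leq C\|v\|_0$. The same decomposition gives
$$\|Rv\|_{s+m}\leq C\|v\|_s+C\|Rv\|_{s+m-d}.$$
By induction on $s$, the operator $R$ preserves $E$ and $\|Rv\|_{s+m}\leq C_s\|v\|_s$ for all integers $s\geq 0$. This proves (S1), (S2), (S4) and admissibility.

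The same estimates hold for $R^\dagger$. From $R^\dagger-R=R^\dagger(\hat D-\hat D^\dagger)R$ we get $\|(R^\dagger-R)v\|_{s+m}\leq Ct^{-d}\|v\|_s$. By (2) we have $\|(\hat a^\dagger-\hat a)v\|_s\leq Ct^{-\min(j,d)}\|v\|_{s+j}$. Replacing the factors of $B^\dagger=R^{\dagger k}\hat a^\dagger R^{\dagger k}$ one at a time gives (S3).
\end{proof}

\section{The classical limit}

Throughout this section $E$ is a smooth module, not necessarily admissible. We attach to it a commutative $C^*$-algebra and let the flows act on the spectrum.

\subsection{Words}
We form words in the letters $R$ and $\hat a$, where $a\in A_Z^j$ and $j\geq0$. Read a word from right to left and keep a counter which starts at $0$. The letter $R$ raises the counter by $1$, and $\hat a$ lowers it by $\lceil j/m\rceil$. The word is {\it good} if the counter never becomes negative. Let $\cW$ be the algebra of operator families spanned by the good words.

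The letters satisfy
\begin{equation}\label{comm}
[\hat a,\hat b]=t^{-d}\,\widehat{[a,b]},\qquad [R,\hat a]=t^{-d}\,R\,\widehat{[a,D]}\,R,
\end{equation}
where the commutators carry their natural degrees. For instance $[a,D]\in A_Z^{j+m-d}$.

\begin{lem}\label{words}
\begin{enumerate}
\item Every element of $\cW$ is bounded.
\item $t^d[\cW,\cW]\subset\cW$.
\item Let $w$ be a good word with $N$ letters $R$ and with further letters $\hat b_1,\dots,\hat b_n$, in this order. Then $w-\hat b_1\cdots\hat b_nR^N\in t^{-d}\cW$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $l$ and $l'$ be the values of the counter before and after a letter $u$. Then $R^{-l'}uR^l$ is bounded, by \eqref{shift}. The word is the product of these factors and a non-negative power of $R$.

(2) The commutator of two good words $u_1\cdots u_n$ and $u'_1\cdots u'_{n'}$ is the sum of the terms
$$u_1\cdots u_{i-1}\,u'_1\cdots u'_{j-1}\,[u_i,u'_j]\,u'_{j+1}\cdots u'_{n'}\,u_{i+1}\cdots u_n.$$
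Insert \eqref{comm}. The letter $\widehat{[a,b]}$ lowers the counter by no more than $\hat a\hat b$ does, and the pair $\widehat{[a,D]}R$ lowers it by no more than $\hat a$ does. So at each position the new counter is at least the sum of a value of the first counter and a value of the second. The new words are therefore good.

(3) Move each $R$ to the right by means of \eqref{comm}. All words that arise are good, for the same reason.
\end{proof}

\subsection{The spectrum}
Let $\cQ$ be the $C^*$-algebra of bounded families of operators on $H$, modulo the families which tend to $0$ in norm. We write $[w]$ for the class of $w$, so that $\|[w]\|=\limsup_{t\to\infty}\|w\|$.

Choose homogeneous generators $z_1,\dots,z_r$ of $Z_\R$ of positive degree, lifts $a_i$ with $\sigma(a_i)=z_i$, and an integer $k_0\geq\max_i\deg z_i$. Put
$$f_0=[R],\qquad f_i=[R^{k_0}\hat a_iR^{k_0}]\quad(1\leq i\leq r).$$
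These elements are self-adjoint by (S3), and they commute by Lemma \ref{words}. They generate a commutative unital $C^*$-algebra $\cC=C(\Omega)$.

By \eqref{res}, the element $\lambda^{-m}+(1-\lambda^{-m})f_0$ is invertible for every $\lambda>0$. Hence $0\leq f_0\leq1$. We define the energy function
$$y:=(1-f_0)/f_0:\ \Omega\to[0,\infty].$$

Let $w$ be as in Lemma \ref{words}(3). Write $\sigma(b_1\cdots b_n)=P(z)=\sum P_\alpha z^\alpha$, where $P$ is weighted homogeneous of the total degree $s$ of the $b_i$. We claim that
\begin{equation}\label{symb}
[w]=\sum_\alpha P_\alpha\, f_1^{\alpha_1}\cdots f_r^{\alpha_r}\,f_0^{\,N-2k_0|\alpha|}\qquad\text{if }N\geq2k_0s.
\end{equation}
Indeed, $b_1\cdots b_n-\sum P_\alpha a^\alpha$ lies in $A^{s-d}$, so by (S2) it contributes $O(t^{-d})$. Now apply Lemma \ref{words}(3) to both sides.

For $\omega\in\Omega$ with $f_0(\omega)>0$, put $x_i=f_i(\omega)f_0(\omega)^{-2k_0}$. Then \eqref{symb} reads
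\begin{equation}\label{eval}
[w](\omega)=P(x)f_0(\omega)^N.
\end{equation}
Apply this to $w=\hat aR^N$. Taking $a=0$ shows that $x$ satisfies all relations among the $z_i$, so $x$ is a point of $X$. Taking $a$ in the annihilator of $E$ shows that $x\in X_E$. Taking $a=D$ gives $h(x)=y(\omega)$.

\subsection{Flows}
From now on $E$ is of nilpotent type.

\begin{lem}\label{egorov}
Let $\omega\in\Omega$ with $y(\omega)=1$. There are a flow $U$ and a homeomorphism $\Phi$ of $\Omega$ such that $[U]^{-1}f[U]=f\circ\Phi$ for all $f\in\cC$, and $y(\Phi\omega)<1$.
\end{lem}

\begin{proof}
Let $x\in X_E$ be the point attached to $\omega$. Choose a real homogeneous $z$ with $\{z,h\}(x)\neq0$. After multiplying $z$ by a power of $h$, we may assume that its degree $j$ is at least $d$. Let $a$ be a lift of $z$ and put $B=R^k\hat aR^k$, with $k$ to be chosen.

Let $\alpha_\tau$ be the automorphism $f\mapsto[U]^{-1}f[U]$ of $\cQ$, with $U$ as in \eqref{flow}. By Lemma \ref{words}, the derivation $\delta w=-it^d[B,w]$ preserves $\cW$. For $w\in\cW$ the family $\delta^2w$ is bounded. Taylor's formula then shows that $\alpha_\tau[w]$ is differentiable in $\tau$, with derivative $\alpha_\tau[\delta w]$.

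Let $w_i$ be the word which represents $f_i$. Then $\delta w_i$ is a combination of good words with at least $2k$ letters $R$. The total degree of their other letters is bounded independently of $k$. If $k$ is large, \eqref{symb} therefore gives polynomials $P_i$ with $[\delta w_i]=P_i(f_0,\dots,f_r)$.

Consequently $\xi_i(\tau)=\alpha_\tau(f_i)$ solves the polynomial system $\xi_i'=P_i(\xi_0,\dots,\xi_r)$ in the Banach algebra $\cQ$, with initial values in $\cC$. This system has a local solution in $\cC$, and solutions in $\cQ$ are unique. So $\alpha_\tau$ restricts to an automorphism of $\cC$ for small $|\tau|$. It is given by a homeomorphism $\Phi_\tau$ of $\Omega$.

Finally, \eqref{comm} gives $\delta R=iR^{k+1}\widehat{[a,D]}R^{k+1}$. By \eqref{eval},
$$\frac{d}{d\tau}\Big|_{\tau=0}f_0(\Phi_\tau\omega)=i\{z,h\}(x)\,f_0(\omega)^{2k+2}\neq0.$$
Hence $y(\Phi_\tau\omega)<1$ for small $\tau$ of one sign.
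\end{proof}

\begin{prop}\label{cover}
There are $0<\theta<1$ and flows $U_1,\dots,U_\nu$, with homeomorphisms $\Phi_1,\dots,\Phi_\nu$ as above, such that
$$y(\omega)\leq\theta^{-2}\quad\Longrightarrow\quad\min_iy(\Phi_i\omega)\leq\theta^2.$$
\end{prop}

\begin{proof}
Use Lemma \ref{egorov} where $y=1$ and the trivial flow where $y<1$. By compactness, finitely many flows suffice to make $\mu:=\min_iy\circ\Phi_i$ smaller than $1$ on $\{y\leq1\}$. As $\theta$ increases to $1$, the compact sets $\{y\leq\theta^{-2},\ \mu\geq\theta^2\}$ decrease to the empty set. So one of them is empty.
\end{proof}

We fix a continuous function $\psi:\R\to[0,1]$ with $\psi(\rho)=0$ for $\rho\leq(1+\theta)^{-1}$ and $\psi(\rho)=1$ for $\rho\geq(1+\theta^2)^{-1}$. Thus $\psi(f_0)$ equals $1$ where $y\leq\theta^2$ and vanishes where $y\geq\theta$. The substitution $f_0\mapsto1-f_0$ replaces $y$ by $1/y$. Proposition \ref{cover} therefore says:
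\begin{equation}\label{partition}
\text{at each point of }\Omega,\text{ one of }\psi(1-f_0),\ \psi(f_0\circ\Phi_1),\dots,\psi(f_0\circ\Phi_\nu)\text{ equals }1.
\end{equation}

\section{Lower bounds for norms}

We now turn \eqref{partition} into an estimate for individual vectors and iterate it.

\subsection{Lowering the energy}
Given $k\geq 1$, we define the {\it energy} of a non-zero vector $v\in E$ by
$$e(v):=\big(p(D^kv)/p(v)\big)^{1/km}.$$

\begin{prop}\label{cool}
Let $E$ be a smooth module of nilpotent type. For every sufficiently large $k$ there are a polynomial $F$ and constants $c>0$, $\gamma<1$, $t_1\geq t_0$ with the following property. If $t:=e(v)\geq t_1$, then for some $i$ the vector $w=F(R_t)U_{i,t}v$ satisfies
$$p(w)\geq c\,p(v),\qquad e(w)\leq\gamma\, e(v).$$
\end{prop}

\begin{proof}
Choose a real polynomial $Q$ with $|Q(\rho)-\rho^{-k}\psi(\rho)|\leq\min(\frac12,\theta^k)$ on $[0,1]$, and put $F(\rho)=\rho^kQ(\rho)$. On $[0,1]$ we then have
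\begin{equation}\label{filter}
|F(\rho)-\psi(\rho)|\leq\tfrac12,\qquad|(1-\rho)^kQ(\rho)|\leq2\theta^k.
\end{equation}
Put $T_0=F(1-R)$ and $T_i=U_i^{-1}F(R)U_i$ for $1\leq i\leq\nu$. Their classes are the real functions $F(1-f_0)$ and $F(f_0\circ\Phi_i)$. By \eqref{partition} and \eqref{filter},
$$\sum_{i=0}^\nu T_i^\dagger T_i\geq\tfrac14-o(1)\qquad(t\to\infty).$$

Normalize $p(v)=1$ and take $t=e(v)$, so that $p(\hat D^kv)=1$. We have $T_0=R^kQ(1-R)\hat D^k$. For large $t$, \eqref{filter} gives $p(T_0v)\leq3\theta^k$. If $9\theta^{2k}<\frac1{10}$ and $t$ is large, it follows that $p(T_iv)^2\geq\frac1{8\nu}$ for some $i\geq1$.

Let $M$ be a bound for all the families $U_i^{\pm1}$. Then $w=F(R)U_iv$ satisfies
$$p(w)\geq c:=M^{-1}(8\nu)^{-1/2}.$$
The constants $M$ and $c$ do not depend on $k$. On the other hand $\hat D^kw=(1-R)^kQ(R)U_iv$, so $p(\hat D^kw)\leq3M\theta^k$ for large $t$. Hence
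$$e(w)/t\leq\gamma:=\theta^{1/m}(3M/c)^{1/km},$$
and $\gamma<1$ if $k$ is large.
\end{proof}

\subsection{The main estimate}

\begin{thm}\label{lower}
Let $E$ be an admissible smooth module of nilpotent type, and let $q$ be an $A$-continuous norm on $E$. Then there are $N$ and $C$ such that
$$p(v)\leq C\,q_N(v)\qquad(v\in E).$$
\end{thm}

\begin{proof}
Choose $l$ with $q\leq Cp_l$, and apply Proposition \ref{cool} with some $k>l$. Increase $t_1$ so that $R$ and the $U_i$ are bounded with respect to $q$ for $t\geq t_1$.

{\it Step 1: bounded energy.} The norm $q$ extends to a continuous semi-norm on $H_l$. Its null space is closed, is stable under $R_t$ for $t\geq t_1$, and meets $E$ trivially. By Lemma \ref{basic}(3) it is zero.

The set $\{v\in E: p(v)=1,\ e(v)\leq t_1\}$ is bounded in $H_k$. Since $E$ is admissible, it is relatively compact in $H_l$, and its closure does not contain $0$. So there is $c_0>0$ with
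$$q(v)\geq c_0\,p(v)\qquad\text{whenever }e(v)\leq t_1.$$

{\it Step 2: iteration.} For $v$ and $w$ as in Proposition \ref{cool} we have $q(w)\leq C_1q(v)$, with $C_1$ independent of $v$. Thus
$$\frac{q(v)}{p(v)}\geq\frac c{C_1}\cdot\frac{q(w)}{p(w)}.$$
After $O(\log(2+e(v)))$ steps the energy is at most $t_1$. Hence $q(v)\geq c'(1+e(v))^{-\kappa}p(v)$ for some $c',\kappa>0$. Since $1+e(v)\leq 2(p_k(v)/p(v))^{1/km}$, we obtain $0<\eta<1$ with
\begin{equation}\label{holder}
p(v)\leq C\,q(v)^{1-\eta}p_k(v)^\eta\qquad(v\in E).
\end{equation}

{\it Step 3: dyadic decomposition.} Choose $N$ with $N(1-\eta)>k\eta$, and put $P(\rho)=1-(1-\rho^k)^N$. Then $P$ is divisible by $\rho^k$, and $1-P$ is divisible by $(1-\rho)^N$. As $1-R=R\hat D$, we get for $t\geq t_1$
$$p_k(P(R_t)v)\leq Ct^{km}p(v),\qquad q(v-P(R_t)v)\leq Ct^{-Nm}q_N(v).$$
Put $s_n=2^nt_1$, $v_0=P(R_{s_0})v$ and $v_n=P(R_{s_n})v-P(R_{s_{n-1}})v$ for $n\geq1$. Then $v=\sum_nv_n$ in $H$. Applying \eqref{holder} to each $v_n$ gives
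$$p(v)\leq C\sum_{n\geq0}2^{nm(k\eta-N(1-\eta))}\,q_N(v)^{1-\eta}p(v)^\eta.$$
The series converges, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}, (1) and (2)]
Applying Theorem \ref{lower} to the vectors $D^nv$, we find $p_l\leq C_lq_{l+N}$ for all $l$. As $q$ is continuous, this proves (1).

Let $T:E\to F$ be a continuous $A$-linear map to a smooth module $(F,p')$. By Lemma \ref{sub} we may replace $E$ by $E/\ker T$. Then $p'\circ T$ is $A$-continuous, so $p_l(v)\leq C_l\,p'_{l+N}(Tv)$ for all $l$. Since $E$ is complete, the range of $T$ is closed.
\end{proof}

By Lemma \ref{sub} and the open mapping theorem, it follows that the category in Theorem \ref{main1} is abelian.

\section{Finiteness and uniqueness of globalizations}

In this section $E$ is admissible and of nilpotent type. We prove Theorem \ref{main1}(3) and then deduce Theorem \ref{main2}.

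\subsection{Finite length}

\begin{prop}
$E$ has finite length.
\end{prop}

\begin{proof}
Suppose that there is an infinite strictly increasing or strictly decreasing chain of smooth submodules. Let $Q_1,Q_2,\dots$ be its successive quotients. By Lemma \ref{sub} they satisfy (S2) and (S3) with common constants. So the space of sequences $(v_n)$, $v_n\in Q_n$, with $\sum_np_l(v_n)^2<\infty$ for all $l$ is a smooth module of nilpotent type.

Apply Proposition \ref{cool} to this module. The operators which occur there preserve each summand. By iteration, every $Q_n$ contains a non-zero vector of energy at most $t_1$, where $k$ and $t_1$ do not depend on $n$. By Lemma \ref{basic}(1), the norm of $R_{t_0}^k$ on $Q_n$ is then bounded below independently of $n$.

But these operators are the compressions of one compact operator to pairwise orthogonal subspaces of $H$. Their norms tend to $0$, which is a contradiction.
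\end{proof}

\subsection{Nuclearity and density of eigenvectors}

\begin{prop}\label{schatten}
$R_{t_0}$ belongs to a Schatten class. In particular $E$ is nuclear.
\end{prop}

\begin{proof}
Let $K_t=\frac12(R_t+R_t^\dagger)$. Let $L_t$ be its spectral subspace for $(\frac12,\infty)$, which is finite-dimensional. Put $\lambda=\theta^{1/m}$.

By \eqref{res}, the class of $K_{\lambda t}$ is the function $(1+y/\theta)^{-1}$. Since $\psi(f_0)$ vanishes where $y\geq\theta$, it is the class of $\phi(K_{\lambda t})$ for a continuous real function $\phi$ which vanishes on $(-\infty,\frac12]$. Also, $\psi(1-f_0)$ is the class of $\psi(1-K_t)$, and this operator vanishes on $L_t$. For large $t$ and all $v\in L_t$, \eqref{partition} therefore gives
$$\sum_{i=1}^\nu p\big(U_i^{-1}\phi(K_{\lambda t})U_iv\big)^2\geq\tfrac12p(v)^2.$$
The range of $\phi(K_{\lambda t})$ lies in $L_{\lambda t}$. Hence $\dim L_t\leq\nu\dim L_{\lambda t}$. Fix a large $s_0$ and put $s_n=\lambda^{-n}s_0$. Then $\dim L_{s_n}\leq C\nu^n$.

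By \eqref{res} we have $R_{s_0}=S_0\cdots S_{n-1}R_{s_n}$ with $S_n=\theta+(1-\theta)R_{s_n}$. Recall that $\|R_t-K_t\|\to0$ and $K_t\geq-o(1)$. So $S_n$ is the sum of an operator of rank at most $\dim L_{s_n}$ and an operator of norm at most $\beta:=\theta+\frac23(1-\theta)<1$.

It follows that $R_{s_0}$ lies within distance $C\beta^n$ of an operator of rank at most $C(\nu+1)^n$. Its singular values therefore decay polynomially. By \eqref{res} the same holds for $R_{t_0}$.
\end{proof}

We use the following form of Keldysh's theorem \cite[Corollary XI.9.31]{DS}. Let a closed densely defined operator on a Hilbert space have its resolvent in the Schatten class of exponent $s$. Suppose that the resolvent is $O(|z|^{-1})$ at infinity along finitely many rays which divide the plane into sectors of angle less than $\pi/s$. Then the generalized eigenvectors span a dense subspace.

\begin{prop}\label{dense}
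The generalized eigenvectors of $D$ span a dense subspace of $E$.
\end{prop}

\begin{proof}
Regard $D$ as a closed operator on $H$ with domain $H_1$. Let $|\zeta|=1$ and $\zeta\neq1$. Then
$$D-\zeta t^m=t^m\big(1-(1+\zeta)R_t\big)R_t^{-1}.$$
The function $1-(1+\zeta)f_0$ has no zero, because $0\leq f_0\leq1$. So the resolvent of $D$ at $\zeta t^m$ exists for large $t$ and is $O(t^{-m})$.

By Proposition \ref{schatten} and Keldysh's theorem, the generalized eigenvectors span a dense subspace of $H$. This subspace is mapped onto itself by $R_{t_0}$. Hence it is contained and dense in every $H_l$.
\end{proof}

This completes the proof of Theorem \ref{main1}.

\subsection{Proof of Theorem \ref{main2}}
Let $E$ be a globalization of a $D$-finite module $V$. We first show that {\it every generalized eigenvector of $D$ in $E$ lies in $V$}.

Every finite-dimensional $D$-stable subspace of $V$ is stable under all $R_t$. It is therefore stable under the Riesz projection $\Pi$ attached to a non-zero eigenvalue of the compact operator $R_{t_0}$. As $\Pi$ has finite rank and $V$ is dense, we get $\Pi H=\Pi V\subset V$, as claimed.

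Let $V'\subset V$ be a submodule. Its closure $E'$ is a smooth submodule of $E$, and so it is a globalization of $V'$. By what we have just shown, $E'\cap V=V'$. Thus $E/E'$ is a globalization of $V/V'$. This proves the assertion on subquotients. It also proves exactness, once functoriality is known.

Now let $F$ be a globalization of a $D$-finite module $W$, and let $\varphi:V\to W$ be $A$-linear. The closure $\Gamma\subset E\oplus F$ of the graph of $\varphi$ is a globalization of this graph. The projection $\Gamma\to E$ has dense range, so it is onto by Theorem \ref{main1}(2).

The kernel of this projection is a smooth submodule of $\Gamma$. It meets the graph trivially, and so it contains no non-zero generalized eigenvector of $D$. By Proposition \ref{dense} it is zero. The open mapping theorem now shows that $\Gamma$ is the graph of a continuous extension $E\to F$ of $\varphi$.

Taking for $\varphi$ the identity gives uniqueness. Conversely, a continuous $A$-linear map $E\to F$ preserves generalized eigenvectors of $D$, so it maps $V$ to $W$. Hence the functor is fully faithful. \qed

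\section{Applications}

In both of the following cases we only have to verify the hypotheses of Proposition \ref{crit} and the condition of nilpotent type.

\subsection{Real reductive groups}
Let $G$ be a linear real reductive group with maximal compact subgroup $K$. Choose orthonormal bases $Y_i$ of $\mathfrak k$ and $X_i$ of $\mathfrak p$ for the Cartan decomposition $\gf=\mathfrak k+\mathfrak p$. Take $A=\mathcal U(\gf_\C)$ with its usual filtration and $d=1$. Let $Z_\R$ be generated by $i\gf$, and let $D=-\sum Y_i^2$.

\begin{cor}[Casselman--Wallach]
Any two $G$-continuous norms on a Harish-Chandra module $V$ have the same smooth vectors.
\end{cor}

\begin{proof}
Every element of the center of $A$ satisfies a polynomial equation on $V$. Hence $X_V$ consists of nilpotent elements. If $x\neq0$ is nilpotent, the Jacobson--Morozov theorem gives $Y\in\gf$ with $\operatorname{ad}^*(Y)x=x$. Then $\{Y,h\}(x)$ is a non-zero multiple of $h(x)$. So $V$ is of nilpotent type.

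Let $q$ be a $G$-continuous norm. By \cite[Theorem 5.5]{BK}, which rests on the polynomial bound for $K$-multiplicities, we may assume that $q$ is Hermitian without changing the smooth vectors. The Casimir element $\mathbf c=\sum X_i^2+D$ satisfies a polynomial equation on $V$, say of degree $n_0$. Replacing $q(v)^2$ by $\sum_{n<n_0}q(\mathbf c^nv)^2$, we may also assume that $\mathbf c$ is bounded.

Let $\|g\|$ be a $K$-bi-invariant algebraic norm on $G$ as in \cite[Sect.~2.1]{BK}. It is smooth, and its derivatives along left-invariant vector fields are $O(\|g\|)$. For large $N$ the norm
$$p(v)^2=\int_Gq(\pi(g)v)^2\,\|g\|^{-N}\,dg$$
is $K$-invariant and equivalent to $q$. Integration by parts shows that $X+X^\dagger$ is bounded for every $X\in\gf$.

Put $\Lambda=(1+D)^{1/2}$. From $\sum X_i^2=\mathbf c-D$ we obtain
$$\sum_ip(X_iv)^2\leq Cp(\Lambda v)^2+Cp(v)\sum_ip(X_iv)\qquad(v\in V).$$
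Hence $X\Lambda^{-1}$ is bounded for all $X\in\gf$. The operators $X$ and $X+X^\dagger$ depend $K$-equivariantly on $X$. They therefore map a $K$-type $\tau$ into the $K$-types of $\gf_\C\otimes\tau$, and so they have orders $1$ and $0$ respectively. The hypotheses of Proposition \ref{crit} follow by taking products.

Thus $\bigcap_s\operatorname{dom}\Lambda^s$ is a globalization of $V$ in our sense. By \cite[Corollary 3.10]{BK} it is the space of smooth vectors for $p$. Now apply Theorem \ref{main2}.
\end{proof}

\begin{rem}
The hypothesis of nilpotent type cannot be omitted. Let $\Gamma$ be a cocompact lattice in $G=\mathrm{SL}(2,\R)$ and take $D=-\sum X_i^2-\sum Y_i^2$. By Proposition \ref{crit}, $C^\infty(\Gamma\backslash G)$ is an admissible smooth module. It has infinite length, and its endomorphism $\exp(-\mathbf c^2)$ does not have closed range.
\end{rem}

\subsection{Rational Cherednik algebras}
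Let $W$ be a complex reflection group acting unitarily on $\hf$. For a reflection $s\in W$, let $\alpha_s\in\hf^*$ be a linear form which defines its fixed hyperplane. We recall the following facts from \cite{EG} and \cite{GGOR}.

The Cherednik algebra $A$ is generated by $W$, the commuting elements $x\in\hf^*$ and the commuting elements $y\in\hf$. For $f\in\C[\hf]$ one has
$$[y,f]=\partial_yf-\sum_sc_s\,\alpha_s(y)\,(\Delta_sf)\,s,\qquad\Delta_s:=\alpha_s^{-1}(1-s),$$
with complex constants $c_s$. Let $A^j$ be spanned by the products of elements of $W$ with $j,j-2,\dots$ elements of $\hf\oplus\hf^*$. This is a quantization with $d=2$, with $\gr A=\C[\hf\oplus\hf^*]\rtimes W$ and $Z=\C[\hf\oplus\hf^*]^W$.

Let $x_i,y_i$ be dual orthonormal bases. The Euler element $D\in\sum x_iy_i+\C W$ satisfies $[D,x]=x$ and $[D,y]=-y$. Category $\mathcal O$ consists of the finitely generated modules on which $\hf$ acts locally nilpotently. These modules are $D$-finite.

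We take for $Z_\R$ the fixed points of the antilinear automorphism which exchanges $x_i$ and $y_i$.

\begin{proof}[Proof of Theorem \ref{main3}]
At a point where $h=\sum x_iy_i$ equals $1$, some $x_i$ is non-zero. Hence some homogeneous $z\in\C[\hf]^W$ of positive degree is non-zero at this point, and $\{h,z\}=\deg(z)\,z$. So every module is of nilpotent type.

Every object of $\mathcal O$ is a quotient of an induced module $M=\C[\hf]\otimes U$. Here $U$ is a finite-dimensional module over $S(\hf)\rtimes W$ on which $\hf$ acts nilpotently. By Theorem \ref{main2} it suffices to globalize $M$. The action on $M$ is
\begin{equation}\label{dunkl}
y=\partial_y\otimes1-\sum_sc_s\alpha_s(y)\,\Delta_s\otimes s+1\otimes y.
\end{equation}

Give $\C[\hf]$ the Fock norm, for which $x_i^\dagger=\partial_i$. Let $\Lambda$ act by $(1+n)^{1/2}$ on polynomials of degree $n$. Choose a $W$-stable decomposition $U=\bigoplus_lU_l$ with $\hf U_l\subset\bigoplus_{l'<l}U_{l'}$, and a $W$-invariant inner product for which it is orthogonal. Define a Hilbert norm on $M$ by
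$$p\Big(\sum_l m_l\Big)^2=\sum_l\|(\Lambda^l\otimes1)m_l\|^2\qquad(m_l\in\C[\hf]\otimes U_l).$$
Then $W$ acts unitarily, and $x_i$ and $\partial_i$ have order $1$. The operators $x_i^\dagger-\partial_i$ and $1\otimes y$ have order $-1$.

For a reflection $s$, choose orthonormal coordinates in which $\alpha_s$ is a multiple of $x_1$. Up to a constant, $\Delta_s$ sends $x_1^n$ to $(1-\lambda_s^n)x_1^{n-1}$, where $\lambda_s\neq1$ is a root of unity. It commutes with $x_i$ and $\partial_i$ for $i\neq1$. Since $\|x_1^n\|^2=n!$, we see that
\begin{equation}\label{zero}
\Delta_s,\quad x_1\Delta_s,\quad\Delta_sx_1,\quad\partial_1\Delta_s,\quad\Delta_s\partial_1\quad\text{all have order }0.
\end{equation}
In particular, every element of $A^j$ has order $j$.

Let $F\in Z$ be homogeneous of degree $j$, and let $F(x,y)\in A^j$ be its lift with all $x$'s to the left. We claim that $F(x,y)-F(x,\partial)$ has order $j-2$. Write the $y$-part of $F$ as a symmetric tensor and insert \eqref{dunkl}. Terms which contain $1\otimes y$, or at least two of the operators $\Delta_s$, have order $j-2$.

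The remaining terms contain exactly one $\Delta_s$. For fixed $s$ we compute their sum in the coordinates adapted to $s$. There $\Delta_s$ can arise only from a factor $y_1$. Since $F$ is $s$-invariant, every monomial of $F$ which contains $y_1$ contains a further factor $x_1$ or $y_1$. We can move $\Delta_s$ past the factors of index different from $1$ until it is adjacent to a factor $x_1$ or $\partial_1$. By \eqref{zero} the term has order $j-2$. This proves the claim.

Every $a\in A_Z^j$ with symbol $F$ differs from $F(x,y)$ by an element of $A^{j-2}$. So $a-F(x,\partial)$ has order $j-2$. If $F$ is real, then $F(x,\partial)^\dagger-F(x,\partial)$ also has order $j-2$, and hence so does $a-a^\dagger$. Taking $a=D$ shows in addition that $D-\Lambda^2$ has order $0$. By Proposition \ref{crit}, the space $\bigcap_s\operatorname{dom}\Lambda^s$ is a globalization of $M$.
\end{proof}

\end{document}
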